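\documentclass[12pt]{iopart}
\usepackage{iopams}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\proof}{\noindent{\it Proof.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\Rea}{\mathop{\rm Re}}
\newcommand{\Ima}{\mathop{\rm Im}}
\begin{document}

\title{Tracy--Widom fluctuations of the frozen corners of the six-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The six-vertex model on an $N\times N$ lattice with domain wall boundary
conditions has four frozen corners. We prove that the side of the largest
frozen square in each corner fluctuates on the scale $N^{1/3}$ according to
the GUE Tracy--Widom law. We also find the limiting distribution of the
number of paths entering such a square. The proof covers all positive
weights with $0\le\Delta<1$ and uses no stochastic monotonicity. It removes
the restriction ${\sf c}\ge\max({\sf a},{\sf b})$ of earlier work, and
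thereby settles the question for every $\Delta<1$.
\end{abstract}

\section{Introduction}

Domain wall boundary conditions (DWBC) for the six-vertex model go back to
Korepin \cite{K}. The partition function is a determinant \cite{I}, a fact
which led to a short proof of the formula counting alternating sign matrices
\cite{Ku}. Bogoliubov, Pronko and Zvonarev \cite{BPZ} found determinants for
the one-point correlation functions at the boundary. Their results pointed
to frozen corners, and they asked for correlation functions inside the
lattice which would describe where the frozen region ends.

The function suited to this purpose is the emptiness formation probability
\cite{CP08}, that is, the probability that a given corner rectangle is
frozen. Colomo and Pronko used it to predict the arctic curve \cite{CP10}.
The prediction was proved at the ice point ${\sf a}={\sf b}={\sf c}$ in
\cite{A}, and limit shapes for a range of weights were announced in
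\cite{Bu}.

The fluctuations of the frozen boundary are expected to follow the
Tracy--Widom law \cite{TW} whenever
$\Delta=({\sf a}^2+{\sf b}^2-{\sf c}^2)/2{\sf ab}<1$; see \cite{LKV} for
simulations. For free fermions this is a theorem of Johansson \cite{J}. At
the ice point the maximum of the outermost path was treated in \cite{ACJ}.
The law of the largest frozen square was derived there from a conjectural
determinant \cite{CP24}, since proved by Li \cite{Li}, and Liao \cite{L}
obtained the Airy line ensemble. The strongest result so far is due to Liao
and Zhang \cite{LZ}, who prove convergence to the Airy line ensemble along
the arctic curve when ${\sf c}\ge\max({\sf a},{\sf b})$. This is exactly the
condition under which their path ensemble is stochastically monotone. It
excludes part of the weights for each $0<\Delta\le1/2$ and all weights with
$1/2<\Delta<1$, and the remaining cases are posed in \cite{LZ} as an open
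problem. Fluctuations for these weights were known at the points where the
arctic curve touches the boundary \cite{GL}, where the scale is $N^{1/2}$.

In this paper we obtain the Tracy--Widom law for all the remaining weights,
at the four points where the arctic curve crosses the diagonals of the
lattice.

We describe configurations by paths. There are $N$ paths, which enter
through the top of the lattice and leave through its left side. A vertex has
weight ${\sf a}$ if its four edges are all empty or all occupied, ${\sf b}$
if a single path goes straight through it, and ${\sf c}$ if a single path
turns at it. Up to a common factor, all positive weights with $0\le\Delta<1$
are given by
\begin{equation}\label{abc}
{\sf a}=\sin(2\theta+\gamma),\qquad {\sf b}=\sin2\theta,\qquad
{\sf c}=\sin\gamma,\qquad \Delta=\cos\gamma,
\end{equation}
with $0<\gamma\le\pi/2$ and $0<2\theta<\pi-\gamma$. Put
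\begin{equation}
\delta=\pi-\gamma,\qquad \kappa=\pi/\delta,\qquad \beta=\delta/2-\theta,
\qquad \rho(x)=\cos x/\sin^3x,
\end{equation}
and define the constants
\begin{eqnarray}
d=\cot\beta-\cot(\beta+\gamma),\qquad
\sigma=(\cot\beta-\kappa\cot\kappa\beta)/d,\label{sigma}\\
\chi=\kappa^3\rho(\kappa\beta)-(1-\sigma)\rho(\beta)
-\sigma\rho(\beta+\gamma),\qquad
\tau=(2\chi)^{1/3}/2d.\label{tau}
\end{eqnarray}
We shall see that $0<\sigma<1/2$ and $\tau>0$. Let $h_N(s)$ be the number of
paths which enter the $s\times s$ square in the lower right corner, and let
$K(x,y)=\int_0^\infty{\rm Ai}(x+t){\rm Ai}(y+t)\,\rmd t$ be the Airy kernel.

\begin{theorem}
Let ${\sf a},{\sf b},{\sf c}>0$ and $0\le\Delta<1$. If
$s=\sigma N-\xi\tau N^{1/3}+o(N^{1/3})$ with $\xi\in\mathbb R$, then for
every $k\ge0$
\begin{equation}\label{main}
\lim_{N\to\infty}\mathbb P(h_N(s)=k)=\frac{(-1)^k}{k!}
\frac{\rmd^k}{\rmd t^k}\det(1-tK)_{L^2(\xi,\infty)}\Big|_{t=1}.
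\end{equation}
In particular, the side $S_N$ of the largest frozen square in the corner
satisfies
\begin{equation}\label{F2}
\lim_{N\to\infty}\mathbb P\left(\frac{\sigma N-S_N}{\tau N^{1/3}}\le\xi\right)
=F_2(\xi)=\det(1-K)_{L^2(\xi,\infty)}.
\end{equation}
\end{theorem}

The right side of (\ref{main}) is the probability that the Airy point
process has exactly $k$ points above $\xi$. Thus the $j$-th path, counted
from the corner, crosses the diagonal with the limit law of the $j$-th
largest GUE eigenvalue. By symmetry the same holds at the opposite corner,
and at the other two corners with $\theta$ and $\beta$ interchanged. Since
$\Delta\le0$ implies ${\sf c}\ge\max({\sf a},{\sf b})$, Theorem 1 and
\cite{LZ} together give the Tracy--Widom law for all positive weights with
$\Delta<1$. At the ice point $\sigma=1-\sqrt3/2$ and
$\tau=2^{-4/3}3^{-1/6}$, in agreement with \cite{CP24}.

In Section 2 we write the distribution of $h_N(s)$ as a sum of squares in an
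auxiliary Hilbert space. This positivity takes the place of monotonicity.
Section 3 contains a reduction formula which removes the outermost particle,
and a determinant formula for the scalar products of the reduced vectors.
Their homogeneous limit is taken in Section 4, and the saddle point is
studied in Section 5. Repeated reduction produces the poles of the
scattering amplitude, which may lie in the way of the steepest descent
contours. In Section 6 we show by analytic continuation that they do not
contribute. The proof is completed in Section 7.

\section{Formulation in an auxiliary Hilbert space}

We assign to a vertex with spectral parameter $\lambda$ the weights
\begin{equation}
{\sf a}=1,\qquad {\sf b}=z(\lambda)=\frac{\sin\lambda}{\sin(\lambda+\gamma)},
\qquad {\sf c}=c(\lambda)=\frac{\sin\gamma}{\sin(\lambda+\gamma)}.
\end{equation}
In the inhomogeneous model the rows carry parameters $\lambda_\alpha$, the
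columns carry parameters $\mu_\nu$, and their crossing has parameter
$\lambda_\alpha+\mu_\nu$. The weights (\ref{abc}) are recovered when all
$\lambda_\alpha$ and $\mu_\nu$ equal $\theta$. Izergin's formula \cite{I}
reads
\begin{equation}\label{IK}
\fl
Z_N=\frac{\prod_{\alpha,\nu}\sin(\lambda_\alpha+\mu_\nu)}
{\prod_{\alpha<\nu}\sin(\lambda_\nu-\lambda_\alpha)\sin(\mu_\nu-\mu_\alpha)}
\det\big[\phi(\lambda_\alpha+\mu_\nu)\big],\qquad
\phi(t)=\frac{\sin\gamma}{\sin t\,\sin(t+\gamma)}.
\end{equation}

Turn the lattice by 45 degrees, and reflect it if necessary, so that the
paths run upwards, the rows go up and to the right, and the columns go up
and to the left. The corner of interest is then the rightmost one.

Consider now an infinite chain of vertical lines labelled by $y\in\mathbb Z$.
Let $\Omega$ be the configuration in which the sites $y\le0$ are occupied by
particles and the sites $y\ge1$ are empty. The configurations which differ
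from $\Omega$ at finitely many sites form an orthonormal basis of a Hilbert
space $\cal H$. For $0<\lambda<\delta/2$ let $B(\lambda)$ be the operator of
one row crossing the chain, with parameter $\lambda$ at every vertex. The
row enters occupied at $-\infty$ and leaves empty at $+\infty$. The adjoint
$B(\mu)^*$ is the operator of a column, which enters empty at $+\infty$ and
leaves occupied at $-\infty$.

We have $0<z(\lambda)<1$, so all sums over the lengths of jumps are
geometric. Hence these operators, and their parts on the half-lines $y\le0$
and $y\ge1$, are bounded on every subspace on which the number of sites
differing from $\Omega$ is bounded. They depend analytically on the
parameters. For two finite sets of parameters define
\begin{equation}
\psi(U|V)=\prod_{\lambda\in U}B(\lambda)\prod_{\mu\in V}B(\mu)^*\,\Omega .
\end{equation}
Let $P_k$ project onto the configurations with $k$ particles on $y\ge1$.

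\begin{lemma}
The operators $B(\lambda)$ and $B(\mu)^*$ all commute. If $|U|=|U'|$ and
$|V|=|V'|$, then $\langle\psi(U'|V'),P_k\psi(U|V)\rangle$ is the total weight
of those DWBC configurations, with rows $U\cup V'$ and columns $U'\cup V$,
in which exactly $k$ paths enter the corner block formed by the rows $U$ and
the columns $U'$.
\end{lemma}

\proof
This is an instance of $Z$-invariance \cite{Bax}, and the argument is the
one used for Cauchy identities in \cite{Bo,WZ}. Two rows commute by the
Yang--Baxter equation, because an extra crossing at either end has weight
one.

Suppose that on the half-line $y\ge1$ a row $\lambda$ lies directly below a
column $\mu$. Add their crossing, with parameter $\lambda+\mu$, beyond a
distant site $M$. Either this vertex is empty and has weight one, or both
lines are occupied near $M$. The second possibility contributes
$O(z(\lambda)^Mz(\mu)^M)$ to any matrix element and disappears as
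$M\to\infty$. Move the crossing to the cut between the sites $0$ and $1$ by
the Yang--Baxter equation. The column now lies below the row on $y\ge1$.
In the same way, if the column lies below the row on $y\le0$, a fully
occupied crossing can be brought from $-\infty$ to the cut, after which the
row lies below the column on $y\le0$. These two moves turn
$B(\mu)^*B(\lambda)$ and $B(\lambda)B(\mu)^*$ into the same diagram, so the
operators commute.

Apply the moves inside $\psi(U|V)$ and inside $\psi(U'|V')$. The columns $V$
are then empty on $y\ge1$, so $P_k$ requires exactly $k$ of the rows $U$ to
be occupied at the cut. Now apply the moves to the pairs $U\times U'$ on
$y\ge1$ and to the pairs $V'\times V$ on $y\le0$. At the end all columns lie
below all rows on the right, where every edge is forced to be empty. All
rows lie below all columns on the left, where every edge is forced to be
occupied. The chain thus contributes one. The crossings gathered at the cut
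form a square lattice with DWBC, whose rightmost block is $U\times U'$.
\eop

Let $\psi$ be the normalized vector $\psi(U|V)$ with $|U|=s$, $|V|=N-s$ and
all parameters equal to $\theta$. By Lemma 1,
$\mathbb P(h_N(s)=k)=\|P_k\psi\|^2$.

For $y\ge1$ let $\Pi_y$ project onto the configurations with no particle at
the sites $y,y+1,\dots$. Let $\Psi_y$ remove the rightmost particle if it is
at $y$, and give zero otherwise. Sorting the configurations by their
rightmost particle, we have
\begin{equation}\label{res}
\Pi_x+\sum_{y\ge x}\Psi_y^*\Psi_y=1,\qquad
\Psi_y\Pi_{y'}=\Psi_y\quad(y<y').
\end{equation}
Sorting them by the $k$ rightmost particles gives
\begin{equation}\label{law}
\mathbb P(h_N(s)=k)=\sum_{y_1>\dots>y_k\ge1}
\|\Pi_1\Psi_{y_k}\cdots\Psi_{y_1}\psi\|^2 .
\end{equation}

\section{Reduction formulae}

The following is a version, for vectors, of the reduction formulae of
\cite{BPZ}.

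\begin{lemma}
If the elements of $U$ are distinct and $y\ge1$, then
\begin{equation}\label{red}
\fl
\Psi_y\psi(U|V)=\sum_{\lambda\in U}c(\lambda)z(\lambda)^{y-1}
\prod_{\lambda'\in U\setminus\lambda}
\frac{\sin(\lambda-\lambda'+\gamma)}{\sin(\lambda-\lambda')}
\prod_{\mu\in V}z(\lambda+\mu)\;\Pi_y\psi(U\setminus\lambda|V).
\end{equation}
\end{lemma}

\proof
Fix a configuration $\eta$ with no particles at or beyond a site $y_0\ge1$,
and consider the coefficient of $\eta\cup\{y\}$ in $\psi(U|V)$ for
$y\ge y_0$. Beyond $y_0$ a single particle travels along the rows $U$. Its
transfer matrix from one site to the next is triangular, with the distinct
diagonal entries $z(\lambda)$. The coefficient is therefore a linear
combination of the powers $z(\lambda)^y$.

To find the term $z(\lambda)^y$, make $\lambda$ the lowest row. The particle
can only move to higher rows, so this term arises only when it reaches $y_0$
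along the row $\lambda$. The sites $y\ge1$ below that row are empty. Hence
the row is occupied at the cut, and it carries the particle to $y_0$ with
weight $z(\lambda)^{y_0-1}$. After the moves of Lemma 1 it passes the
occupied half-line with weight one and goes straight through the empty
columns $V$ with weight $\prod_\mu z(\lambda+\mu)$. The other lines produce
the coefficient of $\eta$ in $\psi(U\setminus\lambda|V)$.

The row $\lambda$ deposits the particle at $y\ge y_0$ with total weight
$c(\lambda)z(\lambda)^{y-1}$. Summing a geometric series, we see that each
higher row $\lambda'$ multiplies the term $z(\lambda)^y$ by
\[
z(\lambda')+\frac{c(\lambda')^2}{z(\lambda)-z(\lambda')}
=\frac{\sin(\lambda-\lambda'+\gamma)}{\sin(\lambda-\lambda')},
\]
and otherwise creates only powers of $z(\lambda')$.
\eop

Take distinct real $\lambda_1,\dots,\lambda_N$ close to $\theta$. Let $U$
consist of the first $s$ of them and $V$ of the rest. Write
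$z_\alpha=z(\lambda_\alpha)$ and $Z=\|\psi(U|V)\|^2$. For
$\balpha=(\alpha_1,\dots,\alpha_k)\in\{1,\dots,s\}^k$ define
\begin{equation}\label{e}
\fl
e_{\balpha}=\frac1{\sqrt Z}\prod_{i<j}(z_{\alpha_j}-z_{\alpha_i})
\prod_{i=1}^k\left[\frac{\sqrt{\sin\gamma}}{\sin(\lambda_{\alpha_i}+\gamma)}
\frac{\prod_{\nu=1}^N\sin(\lambda_{\alpha_i}+\lambda_\nu)}
{\prod_{\nu\ne\alpha_i}\sin(\lambda_{\alpha_i}-\lambda_\nu)}\right]
\psi(U\setminus\lambda_{\balpha}|V),
\end{equation}
which is zero if two indices coincide. With $z=z(\lambda)$ and
$z'=z(\lambda')$, we shall use the three identities
\begin{eqnarray}
z'-z=\frac{\sin\gamma\,\sin(\lambda'-\lambda)}
{\sin(\lambda+\gamma)\sin(\lambda'+\gamma)},\nonumber\\
b(\lambda,\lambda'):=z+z'-2\Delta zz'
=\frac{\sin\gamma\,\sin(\lambda'+\lambda)}
{\sin(\lambda+\gamma)\sin(\lambda'+\gamma)},\label{bG}\\
G(\lambda,\lambda'):=1-2\Delta z+zz'
=\frac{\sin\gamma\,\sin(\lambda'-\lambda+\gamma)}
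{\sin(\lambda+\gamma)\sin(\lambda'+\gamma)}.\nonumber
\end{eqnarray}

By Lemma 1, the scalar product of two reduced vectors is a partition
function with $k$ rows and $k$ columns deleted. By (\ref{IK}) it is
proportional to a minor of the matrix
${\cal Z}=[\phi(\lambda_\alpha+\lambda_\nu)]_{\alpha,\nu=1}^N$. Jacobi's
formula for complementary minors gives
\begin{equation}\label{gram}
\langle e_{\balpha},e_{\balpha'}\rangle=
\det\big[({\cal Z}^{-1})_{\alpha_i\alpha'_j}\big]_{i,j=1}^k
\prod_{i,j=1}^kb(\lambda_{\alpha_i},\lambda_{\alpha'_j}).
\end{equation}
Indeed, the factors in (\ref{e}) cancel the change in the prefactor of
(\ref{IK}), including the sign in Jacobi's formula, except for the factors
$\sin(\lambda_{\alpha_i}+\lambda_{\alpha'_j})$, which are deleted twice.

In the same normalization Lemma 2 becomes
\begin{equation}\label{red2}
\Psi_ye_{\balpha}=\Pi_y\sum_{\alpha=1}^s
\frac{z_\alpha^{y-1}A(\lambda_\alpha)}
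{\sqrt{\sin\gamma}\,\prod_{i}G(\lambda_{\alpha_i},\lambda_\alpha)}\,
e_{\balpha,\alpha},
\end{equation}
where
\begin{equation}\label{A}
A(\lambda)=\prod_{\lambda'\in U}
\frac{\sin(\lambda-\lambda'+\gamma)}{\sin(\lambda+\lambda')}
\prod_{\mu\in V}\frac{\sin(\lambda-\mu)}{\sin(\lambda+\mu+\gamma)}.
\end{equation}

\section{Determinant representations in the homogeneous limit}

Let $f(u_1,\dots,u_k)$ be holomorphic near $(\theta,\dots,\theta)$ and
divisible by $\prod_i\sin^{N-s}(u_i-\theta)$. Deform this factor to
$\prod_i\prod_{\mu\in V}\sin(u_i-\mu)$ and form the vector
$\sum_{\balpha}f(\lambda_{\balpha})e_{\balpha}$. The deformed factor cancels
the denominators in (\ref{e}) which involve $V$. What remains is symmetric
in $U$ and has at most simple poles at coinciding parameters, so it has no
poles. It therefore has a limit $E[f]\in\cal H$ as all
$\lambda_\alpha\to\theta$. For $k=0$ we have $E[1]=\psi$. Formula
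(\ref{red2}) turns into
\begin{equation}\label{red3}
\Psi_yE[f]=\Pi_yE\left[f(u_1,\dots,u_k)\,
\frac{z(u)^{y-1}A(u)}{\sqrt{\sin\gamma}\,\prod_iG(u_i,u)}\right],
\end{equation}
where $u$ is the last of the $k+1$ variables. From now on $A$ denotes the
homogeneous limit of (\ref{A}).

To take the limit of (\ref{gram}) we use the Laplace representation of
$\phi$ \cite{ZJ} and compare its weight with a solvable one, as is also done
in \cite{LZ}. For $0<\Rea t<\delta$,
\begin{equation}
\fl
\phi(t)=\int_{\mathbb R}\rme^{x(t-\delta/2)}m(x)\,\rmd x,\qquad
\phi_0(t):=\frac\kappa{\sin\kappa t}
=\int_{\mathbb R}\rme^{x(t-\delta/2)}m_0(x)\,\rmd x,
\end{equation}
with $m(x)=\sinh(\gamma x/2)/\sinh(\pi x/2)$ and
$m_0(x)=1/(2\cosh(\delta x/2))$. Their ratio satisfies
\begin{equation}\label{ratio}
\fl
\frac{m(x)}{m_0(x)}=1-\frac{\sinh((\delta-\gamma)x/2)}{\sinh(\pi x/2)}
\in\Big[\frac{2\gamma}\pi,1\Big],\qquad
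\lim_{|x|\to\infty}\frac{m(x)}{m_0(x)}=1 .
\end{equation}

Introduce
\begin{equation}
\zeta(\lambda)=\frac{\sin\kappa(\lambda-\theta)}{\sin\kappa(\lambda+\theta)},
\qquad
\ell(\lambda)=\frac{\sqrt{\kappa\sin2\kappa\theta}}{\sin\kappa(\lambda+\theta)}.
\end{equation}
The function $\zeta$ maps the strip $0<\Rea\lambda<\delta/2$ conformally onto
the unit disc, sending $0,\theta,\delta/2$ to $-1,0,1$. We regard
$z,\ell,A,b,G$ as functions of $\zeta$ whenever convenient. The function $z$
is continuous on the closed disc, with $|z|<1$ inside and $z=1$ at
$\zeta=1$. One checks that
\begin{equation}\label{hardy}
\frac{\rmd\zeta}{\rmd\lambda}=\ell^2,\qquad
\phi_0(\lambda+\mu)=\frac{\ell(\lambda)\ell(\mu)}{1-\zeta(\lambda)\zeta(\mu)}.
\end{equation}

Define $p_n(x)$ by
$\rme^{x(\lambda-\delta/4)}=\ell(\lambda)\sum_{n\ge0}p_n(x)\zeta(\lambda)^n$.
By (\ref{hardy}) the $p_n$ are orthonormal in $L^2(m_0\,\rmd x)$. Up to a
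common factor they are Meixner--Pollaczek polynomials, with
\begin{equation}
\fl
\sum_{n\ge0}p_n(x)\zeta^n=p_0(x)\,
(1-\zeta\rme^{2\rmi\kappa\theta})^{-1/2+\rmi x/2\kappa}
(1-\zeta\rme^{-2\rmi\kappa\theta})^{-1/2-\rmi x/2\kappa}.
\end{equation}
Darboux's method \cite{Sz} gives $p_n(x)=O(n^{-1/2})$, uniformly for bounded
real $x$. Let $M$ be the $N\times N$ matrix with entries
$\int p_np_{n'}m\,\rmd x$, $0\le n,n'<N$. By (\ref{ratio}),
\begin{equation}\label{M}
2\gamma/\pi\le M\le1 .
\end{equation}

An admissible function of one variable has an expansion
\begin{equation}\label{jet}
f=\ell\sum_{j=0}^{s-1}f_j\,\zeta^{N-1-j}+O(\zeta^N).
\end{equation}
Put $|f|^2=\sum_j|f_j|^2$ and
$(f,g)=\sum_{j,j'}\overline{f_j}\,(M^{-1})_{N-1-j,N-1-j'}\,g_{j'}$. For
several variables we use the tensor powers of these forms.

Pass from the values of $f/\ell$ at the points $\lambda_\alpha$ to its
divided differences in $\zeta$. This turns $\cal Z$ into a matrix which
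tends to $M$. Hence, for deformed functions $f$ and $g$, the sum
$\sum_{\alpha,\nu=1}^N\overline{f(\lambda_\alpha)}
({\cal Z}^{-1})_{\alpha\nu}g(\lambda_\nu)$ tends to $(f,g)$. Only
$\alpha,\nu\le s$ contribute to it, because $f$ and $g$ vanish on $V$.
Expand $\prod_{i,j}b$ into monomials as $\sum_{p,q}b_{pq}z^pz'^q$, where $p$
and $q$ are multi-indices. Then (\ref{gram}) gives
\begin{equation}\label{gram2}
\langle E[f],E[g]\rangle=\sum_{\pi\in S_k}{\rm sgn}(\pi)\sum_{p,q}b_{pq}\,
\big(z^pf,(z^qg)^\pi\big),
\end{equation}
where the superscript $\pi$ permutes the variables.

Multiplication by $z$ is a contraction for $|\cdot|$, since $|z|\le1$ in the
disc. From (\ref{M}) and (\ref{gram2}) we get the basic bound
\begin{equation}\label{bound}
\|E[f]\|\le C\,|f| .
\end{equation}
Here and below $C$ and $c$ are positive constants which may depend on $k$,
$\xi$ and the weights, but not on $N$. In particular, $E[f]$ depends only on
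the coefficients in (\ref{jet}).

For $|\omega|\le1$ let $r_\omega$ be the function with coefficients
$(r_\omega)_j=\omega^j$. Cauchy's formula says that, modulo $O(\zeta^N)$,
\begin{equation}\label{cauchy}
f=\oint\frac{f(\omega)}{\ell(\omega)\,\omega^N}\,r_\omega\,
\frac{\rmd\omega}{2\pi\rmi},
\end{equation}
the contour being a small circle around zero. We set
\begin{equation}
v(\bomega)=E[r_{\omega_1}\otimes\cdots\otimes r_{\omega_k}].
\end{equation}
This is a polynomial in $\bomega$ with values in $\cal H$. By (\ref{bound})
its norm on the closed unit polydisc is at most $CN^{k/2}$.

From now on $s$ is as in Theorem 1, and $\epsilon=N^{-1/3}$.

\begin{lemma}
If all $\omega_i$ and $\omega_j'$ have modulus $1-\epsilon$, then
$\|v(\bomega)\|\le C\epsilon^{-k/2}$. If moreover their arguments are
$O(\epsilon)$, then
\begin{equation}\label{gram3}
\langle v(\bomega),v(\bomega')\rangle=(2-2\Delta)^{k^2}
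\det\left[\frac1{1-\bar\omega_i\omega_j'}\right]+o(\epsilon^{-k}).
\end{equation}
\end{lemma}

\proof
The first claim follows from (\ref{bound}) and $|r_\omega|^2\le1/\epsilon$.

Multiplication by a series $w=\sum_nw_n\zeta^n$ acts on the coefficients by
\begin{equation}\label{mult}
(wf)_j=\sum_{n<s-j}w_nf_{j+n}.
\end{equation}
For $w=z$ the untruncated sequence $(\omega^j)_{j\ge0}$ is an eigenvector of
the corresponding contraction, with eigenvalue $z(\omega)$. Since
$|\omega|^s\to0$ and $z(\omega)\to1$, we get
$|zr_\omega-r_\omega|=o(\epsilon^{-1/2})$. So in (\ref{gram2}) each factor
$b$ may be replaced by its value $2-2\Delta$ at $z=z'=1$.

It remains to replace $M^{-1}$ by $1$. By (\ref{M}) it is enough to show
that $|(M-1)r_\omega|^2=o(1/\epsilon)$. Put
$R(x)=\sum_{j<s}\omega^jp_{N-1-j}(x)$. Bessel's inequality gives
\[
|(M-1)r_\omega|^2\le\int(m/m_0-1)^2|R|^2m_0\,\rmd x,\qquad
\int|R|^2m_0\,\rmd x\le1/\epsilon .
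\]
All indices $N-1-j$ are at least $N-s\ge cN$. Thus
$R=O(N^{-1/2}/\epsilon)=o(1)$ on every bounded interval. Outside a large
interval $m/m_0-1$ is as small as we wish, by (\ref{ratio}).
\eop

\section{The saddle point}

Write $A=A_1^sA_2^{N-2s}$, where
\begin{equation}
\fl
A_1(\lambda)=\frac{\sin(\lambda-\theta)\sin(\lambda-\theta+\gamma)}
{\sin(\lambda+\theta)\sin(\lambda+\theta+\gamma)},\qquad
A_2(\lambda)=\frac{\sin(\lambda-\theta)}{\sin(\lambda+\theta+\gamma)}.
\end{equation}
Near $\zeta=1$ put $\lambda=\delta/2+w$ and
$\Lambda_x(w)=\log[\sin(x+w)/\sin(x-w)]$. Then
\begin{equation}\label{phase}
\log(A\zeta^{-N})=(N-s)\Lambda_\beta(w)+s\Lambda_{\beta+\gamma}(w)
-N\Lambda_{\kappa\beta}(\kappa w).
\end{equation}
Since $\Lambda_x(w)=2w\cot x+\frac23\rho(x)w^3+O(w^5)$, the right side equals
\begin{equation}\label{taylor}
2d\,(\sigma N-s)\,w-\case23N\chi w^3+O(N^{1/3}|w|^3+N|w|^5).
\end{equation}

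Let us check that $0<\sigma<1/2$. We have $d>0$, and $\sigma>0$ because
$x\cot x$ decreases. The inequality $\sigma<1/2$ is equivalent to
$\cot\beta+\cot(\beta+\gamma)<2\kappa\cot\kappa\beta$. In partial fractions
this reads
\[
\sum_{n\in\mathbb Z}\frac{2\theta}{(\delta/2+n\pi)^2-\theta^2}<
\sum_{n\in\mathbb Z}\frac{2\theta}{(\delta/2+n\delta)^2-\theta^2},
\]
which follows by comparing the terms, since $\delta<\pi$.

\begin{lemma}
We have $\chi>0$. For $\omega=(1-\epsilon)\rme^{\rmi\varphi}$ with
$|\varphi|\le\pi$,
\begin{equation}\label{decay}
|A(\omega)\omega^{-N}|\le C\exp(-c\,\varphi^2/\epsilon^2).
\end{equation}
\end{lemma}

\proof
The functions $A_1/\zeta$ and $A_2/\zeta$ are holomorphic in the disc and
continuous on its closure. The unit circle consists of a right arc,
$\Rea\lambda=\delta/2$, and a left arc, $\Rea\lambda=0$. Both functions have
modulus one on the right arc. On the left arc we use
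$|\sin(x+\rmi y)|^2=\sin^2x+\sinh^2y$ together with
\[
\sin^2(\gamma-\theta)\le\sin^2(\gamma+\theta),\qquad
\sin^2\theta<\sin^2(\gamma+\theta).
\]
The first inequality is where we need $\gamma\le\pi/2$. It follows that
$|A_1|\le1$ and $|A_2|<1$ on the open left arc. Hence both $A_1/\zeta$ and
$A_2/\zeta$ are bounded by one in the disc. Their only zero in the closed
disc is the zero $\zeta_*=\zeta(\theta-\gamma)\in[-1,0)$ of $A_1$, which is
present when $\theta\ge\gamma$.

The nonnegative function
\[
u=-\sigma\log|A_1/\zeta|-(1-2\sigma)\log|A_2/\zeta|
\]
is therefore the Poisson integral of an even density, which is positive on
the open left arc and zero on the right arc. If $\theta>\gamma$, one must
add $\sigma$ times the Green function with pole at $\zeta_*$. The inward
normal derivative of $u$ at $\rme^{\rmi\varphi}$ is
\[
q(\varphi)=\int\frac{\nu(\rmd\varphi')}{\sin^2((\varphi'-\varphi)/2)}
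+\sigma\,{\bf 1}_{\theta>\gamma}
\frac{1-\zeta_*^2}{|\rme^{\rmi\varphi}-\zeta_*|^2},
\]
where $\nu$ is a constant multiple of that density. On the open right arc
the first term is even and has positive second derivative. On the open left
arc it is infinite. The second term is nondecreasing in $|\varphi|$.

By (\ref{phase}) and (\ref{taylor}) with $s$ replaced by $\sigma N$, we have
$u+\sigma\log|\zeta|=\frac23\chi\Rea w^3+O(|w|^5)$ near $\zeta=1$. Therefore
$q(0)=\sigma$, and $q''(0)>0$ means that $\chi>0$. We also get
$q(\varphi)-\sigma\ge c\varphi^2$ on the whole circle.

Near $\zeta=1$ the function $u+\sigma\log|\zeta|$ is harmonic across the
circle and odd in $\log|\zeta|$. At $\omega$ it thus equals
$|\log(1-\epsilon)|\,(q(\varphi)-\sigma)+O(\epsilon^3)$. For $\varphi$
bounded away from zero, Fatou's lemma and compactness show that it is at
least $c\epsilon$. So for all $\varphi$
\[
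u(\omega)+\sigma\log|\omega|\ge c\epsilon\varphi^2-C\epsilon^3 .
\]
Finally, choose $N'=N-O(N^{1/3})$ with $s\ge\sigma N'$ and
$N-2s\ge(1-2\sigma)N'$. Then
\[
|A\omega^{-N}|=|A_1/\omega|^s\,|A_2/\omega|^{N-2s}\,|\omega|^{-s}
\le C\rme^{-N'(u+\sigma\log|\omega|)},
\]
and (\ref{decay}) follows from $N\epsilon^3=1$.
\eop

\section{Elimination of the scattering poles}

For $y\ge1$ put
\begin{equation}
a_y(\omega)=\frac{z(\omega)^{y-1}A(\omega)}
{\sqrt{\sin\gamma}\;\ell(\omega)\,\omega^N}.
\end{equation}
For $|\omega|\le1-\epsilon$ the Schwarz--Pick lemma gives
\begin{equation}\label{pick}
|z(\omega)|\le1-c\epsilon,\qquad
|\ell(\omega)|^{-2}=|\rmd\lambda/\rmd\zeta|\le C/\epsilon .
\end{equation}

Fix a small $\varphi_0>0$, and define the arc and the domain
\begin{eqnarray*}
{\cal C}=\{(1-\epsilon)\rme^{\rmi\varphi}:\ |\varphi|\le\varphi_0\},\\
{\cal T}=\{t:\ |t|<1,\ |\Ima t|<\varphi_0,\ \Rea t>-\varphi_0\}.
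\end{eqnarray*}
If $0\le z\le1$ and $z'=1$, then
$G=1-(2\Delta-1)z\ge\min(1,2-2\Delta)>0$. By continuity we can choose
$\varphi_0$ so that, for large $N$,
\begin{equation}\label{Gpos}
|G(t\rme^{\rmi\varphi},\omega)|\ge c\qquad
(t\in{\cal T},\ |\varphi|\le\varphi_0,\ \omega\in{\cal C}).
\end{equation}

The next lemma says that in the reduction formula one may keep only the arc
$\cal C$. A direct deformation of the contour does not show this, because it
may cross zeros of $G$ whose residues we cannot estimate. We prove the
formula for small $\bomega$ and then continue it analytically. This is
possible because $\Psi_y$ is a bounded operator.

\begin{lemma}
Define
\begin{equation}
R_y(\bomega)=\Psi_yv(\bomega)-\Pi_y\int_{\cal C}
\frac{a_y(\omega)}{\prod_iG(\omega_i,\omega)}\,v(\bomega,\omega)\,
\frac{\rmd\omega}{2\pi\rmi}.
\end{equation}
Then $\sum_{y\ge1}\|R_y(\bomega)\|^2\le C\exp(-cN^{1/3})$ for all
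$\bomega\in{\cal C}^k$.
\end{lemma}

\proof
By (\ref{red3}), and by (\ref{cauchy}) applied to the last variable,
\begin{equation}\label{exact}
\fl
\Psi_yv(\bomega)=\Pi_y\oint a_y(\omega)\,
E\left[\frac{r_{\omega_1}}{G(\cdot,\omega)}\otimes\cdots\otimes
\frac{r_{\omega_k}}{G(\cdot,\omega)}\otimes r_\omega\right]
\frac{\rmd\omega}{2\pi\rmi}.
\end{equation}
The integrand involves only finitely many Taylor coefficients of
$1/G(\cdot,\omega)$ at zero. It is therefore holomorphic for
$0<|\omega|<1$, except where $G(0,\omega)=0$. By (\ref{bG}), the only zero
of $G(0,\omega)$ in the closed disc is the point $\zeta_*$, present when
$\theta\ge\gamma$, at which $A_1$ also vanishes.

In that case let $\cal O$ be a small fixed disc around $\zeta_*$. We choose
it away from $0$ and $\cal C$, and so small that
$|A_1(\omega)/\omega^2|\le1/2$ on its part in the unit disc. There
$|A\omega^{-N}|\le2^{-s}$. If $\theta<\gamma$, let $\cal O$ be empty. Deform
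the contour in (\ref{exact}) to the boundary $\Gamma$ of
$\{|\omega|<1-\epsilon\}\setminus\cal O$. By Lemma 4 and (\ref{pick}),
\begin{equation}\label{ay}
\fl
|a_y|\le CN\rme^{-c\epsilon y}\quad\mbox{on }\Gamma,\qquad
|a_y|\le C\rme^{-cN^{2/3}}\rme^{-c\epsilon y}\quad
\mbox{on }\Gamma\setminus{\cal C}.
\end{equation}

There is a constant $t_0\in(0,\varphi_0/2)$ such that
$|G(\zeta,\omega)|\ge c$ for $|\zeta|\le2t_0$ and $\omega\in\Gamma$. Suppose
first that all $|\omega_i|\le t_0$. The $n$-th Taylor coefficient of
$1/G(\cdot,\omega)$ is $O((2t_0)^{-n})$, so (\ref{mult}) gives
\[
\left|\frac{r_{\omega_i}}{G(\cdot,\omega)}
-\frac{r_{\omega_i}}{G(\omega_i,\omega)}\right|\le C\sqrt s\,2^{-s}.
\]
By (\ref{bound}) and (\ref{ay}) we may thus replace $G(\cdot,\omega)$ by
$G(\omega_i,\omega)$ in (\ref{exact}) and then discard
$\Gamma\setminus\cal C$. We obtain
\begin{equation}\label{small}
\sum_y\|R_y(\bomega)\|^2\le C\rme^{-cN^{2/3}}\qquad(|\omega_i|\le t_0).
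\end{equation}

Now fix angles $|\varphi_i|\le\varphi_0$ and consider
\[
F(t)=\big(R_y(t\rme^{\rmi\varphi_1},\dots,t\rme^{\rmi\varphi_k})\big)_{y\ge1}
\in\ell^2(\mathbb N;{\cal H}).
\]
By (\ref{Gpos}) this function is holomorphic in $\cal T$. It satisfies
$\|F\|\le N^C$ there. For the first term of $R_y$ this follows from
$\sum_y\Psi_y^*\Psi_y\le1$ and $\|v\|\le CN^{k/2}$. For the second term it
follows from (\ref{Gpos}) and (\ref{ay}).

The function $\log\|F\|$ is subharmonic. It is at most $C\log N$ in $\cal T$
and at most $C-cN^{2/3}$ for $|t|\le t_0$. The domain
${\cal T}\setminus\{|t|\le t_0\}$ does not depend on $N$, and its boundary
is smooth near $t=1$. By Hopf's lemma, the harmonic measure of the inner
circle seen from $t=1-\epsilon$ is at least $c\epsilon$. The two-constants
theorem \cite{R} now gives
\[
\log\|F(1-\epsilon)\|\le C\log N-c\epsilon N^{2/3}=C\log N-cN^{1/3},
\]
which is the claim.
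\eop

\section{The thermodynamic limit}

For ${\bi y}=(y_1,\dots,y_k)$ with all $y_i\ge1$, in any order, define
\begin{equation}
\Phi_{\bi y}=\int_{{\cal C}^k}\prod_{i<j}\frac1{G(\omega_i,\omega_j)}\,
v(\bomega)\prod_{i=1}^ka_{y_i}(\omega_i)\frac{\rmd\omega_i}{2\pi\rmi},
\qquad \Phi_\emptyset=\psi .
\end{equation}
Lemma 5 and the bounds (\ref{Gpos}) and (\ref{ay}) imply
\begin{equation}\label{step}
\sum_{{\bi y},\,y}\|\Psi_y\Phi_{\bi y}-\Pi_y\Phi_{{\bi y},y}\|^2
\le C\rme^{-cN^{1/3}} .
\end{equation}

Let us compute the norms of these vectors. Put $L_0=(2N\chi)^{1/3}$ and
$L=L_0/(2\tan(\gamma/2))$. The function $\ell$ is bounded away from zero on
$\cal C$. So Lemmas 3 and 4 and (\ref{pick}) give
\begin{equation}\label{dom}
L^k\|\Phi_{\bi y}\|^2\le C\prod_i\rme^{-cy_i/L}.
\end{equation}
The same estimates justify dominated convergence in the variables
$\varphi_i/\epsilon$.

Write $\lambda=\delta/2-W/L_0$. In the limit, the arc $\cal C$ becomes a
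vertical line with $\Rea W>0$. Suppose that $y/L\to t$. Using
(\ref{taylor}), (\ref{hardy}) and the value $2\tan(\gamma/2)$ of
$\rmd\log z/\rmd\lambda$ at $\delta/2$, we find
\[
\fl
z^{y-1}A\omega^{-N}\to\rme^{W^3/3-(\xi+t)W},\qquad
\frac{\rmd\omega}{\ell(\omega)}=-\frac{\ell(\omega)\,\rmd W}{L_0},\qquad
\frac{\overline{\ell(\omega)}\,\ell(\omega')}{1-\bar\omega\omega'}
\sim\frac{L_0}{\overline W+W'}.
\]
Each factor $G$ tends to $2-2\Delta$, and there are $k(k-1)$ of them in the
squared norm. They cancel all but $k$ of the factors $2-2\Delta$ in
(\ref{gram3}). Each of the $k$ particles therefore carries the constant
$(2-2\Delta)/(L_0\sin\gamma)=1/L$. Finally,
\[
\frac1{\overline W+W'}=\int_0^\infty\rme^{-x(\overline W+W')}\rmd x,\qquad
\int\rme^{W^3/3-xW}\frac{\rmd W}{2\pi\rmi}={\rm Ai}(x).
\]
We conclude that, whenever $y_i/L\to t_i$,
\begin{equation}\label{airy}
L^k\|\Phi_{\bi y}\|^2\longrightarrow
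\det\big[K(\xi+t_i,\xi+t_j)\big]_{i,j=1}^k .
\end{equation}

We now return to (\ref{law}). Applying (\ref{step}) $k$ times, together with
(\ref{res}), we get
\begin{equation}
\mathbb P(h_N(s)=k)=\sum_{y_1>\dots>y_k\ge1}\|\Pi_1\Phi_{\bi y}\|^2+o(1).
\end{equation}
The remaining projection is removed by the first identity in (\ref{res}):
\begin{equation}\label{iter}
\fl
\|\Pi_x\Phi_{\bi y}\|^2=\|\Phi_{\bi y}\|^2-\sum_{x'\ge x}
\|\Psi_{x'}\Phi_{\bi y}\|^2
=\|\Phi_{\bi y}\|^2-\sum_{x'\ge x}\|\Pi_{x'}\Phi_{{\bi y},x'}\|^2
+\mbox{error}.
\end{equation}
By (\ref{step}), (\ref{dom}) and the Cauchy--Schwarz inequality, the error
remains $o(1)$ after summation over ${\bi y}$, whatever the choice of
$x=x({\bi y})$.

The iteration of (\ref{iter}) resembles the quantum Gelfand--Levitan series
\cite{CTW}. Here every remainder is a squared norm, so the series can be
truncated as in the Bonferroni inequalities. Put
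\[
I_{k,j}=\sum_{y_1>\dots>y_k\ge1}\ \sum_{1\le x_1\le\dots\le x_j}
\|\Phi_{{\bi y},{\bi x}}\|^2 .
\]
After $n$ steps the remainder is the sum $I_{k,n}$ with the projection
$\Pi_{x_n}$ inserted in each term. Thus for every fixed $n\ge1$
\begin{equation}\label{bonf}
\left|\mathbb P(h_N(s)=k)-\sum_{j=0}^{n-1}(-1)^jI_{k,j}\right|
\le I_{k,n}+o(1).
\end{equation}
By (\ref{dom}) and (\ref{airy}),
\[
\lim_{N\to\infty}I_{k,j}=\frac1{k!\,j!}\int_{(\xi,\infty)^{k+j}}
\det\big[K(t_i,t_{i'})\big]\,\rmd t_1\cdots\rmd t_{k+j}.
\]
The kernel $K$ is positive, so by Hadamard's inequality this limit is at
most $(\int_\xi^\infty K(t,t)\,\rmd t)^{k+j}/(k!\,j!)$. In (\ref{bonf}) let
first $N\to\infty$ and then $n\to\infty$. The resulting series is the
Fredholm expansion of the right side of (\ref{main}). Since $S_N\ge s$ if
and only if $h_N(s)=0$, the case $k=0$ gives (\ref{F2}). Theorem 1 is
proved.

\section{Conclusion}

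We have found the scaling limit of the emptiness formation probability of a
square corner, and of the whole distribution of the number of paths entering
it, for all positive weights with $0\le\Delta<1$. The limit is given by the
Airy kernel, with the centre (\ref{sigma}) and the scale (\ref{tau}).
Combined with \cite{LZ}, this shows that the largest frozen square has
Tracy--Widom fluctuations throughout the region $\Delta<1$. For
${\sf a}={\sf b}$ the new range includes the $x$-enumeration of alternating
sign matrices with $0<x<1$.

The only integrable input is the Yang--Baxter equation and the determinant
(\ref{IK}). No determinant or Pfaffian formula for the emptiness formation
probability is needed, and the Airy determinant emerges only in the limit.

The problem posed in \cite{LZ} is wider than what is proved here. For a
rectangular corner the two vectors in Lemma 1 are different, so the
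probability is no longer a squared norm. Both the boundedness argument of
Section 6 and the inequality (\ref{bonf}) depend on this property. For
${\sf c}<\max({\sf a},{\sf b})$ we therefore do not obtain the fluctuations
at points of the arctic curve off the diagonals, nor the joint law of
several points. These questions remain open.

\end{document}
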